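\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}
\title[The optimal Manin--Mumford bound over function fields]{The optimal Manin--Mumford bound for curves of large genus over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\sK}{\mathsf K}
\newcommand{\ff}{\mathfrak f}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\begin{abstract}
We show that a non-isotrivial curve of sufficiently large genus $g$ over a function field of characteristic zero has at most $2g+6$ torsion points in any Abel--Jacobi embedding, and that this number is attained. In arbitrary characteristic we obtain the bound $2g+18$, and the bound $2g-2$ for non-hyperelliptic curves. The latter is optimal in characteristic different from $2$. These results follow from a structure theorem: a torsion packet of size proportional to the genus consists almost entirely of total ramification points of one cover. The proof applies the Hodge index theorem to the components of an auxiliary divisor on the square of the curve.
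\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\ge2$ over a field $K$, with Jacobian $J$. For a divisor $D$ of degree $1$, let $j_D\colon X\to J$ be the Abel--Jacobi embedding. The points of $X(\overline K)$ that $j_D$ maps to torsion points form a \emph{torsion packet}. The Manin--Mumford conjecture, proved by Raynaud \cite{Ray83}, says that torsion packets are finite in characteristic $0$. We recall what is known about their size.

\subsection*{Uniformity}
K\"uhne \cite{Kuh21} bounded the size of a packet in characteristic $0$ in terms of $g$ alone. Yuan \cite{Yua21} gave another proof, which also covers non-isotrivial curves in positive characteristic.

\subsection*{Quantitative bounds}
The bounds of Coleman \cite{Col85} and Buium \cite{Bui96} depend on a prime of good reduction. For non-isotrivial curves over function fields of any characteristic, Looper, Silverman and Wilms \cite[Theorem 1.1]{LSW} proved the bound $16g^2+32g+124$, and about half of this in characteristic $0$. Building on their method, Yu, Yuan and Zhou \cite{YYZ26} obtained $3.2\cdot10^{11}g^{17/3}$ for all curves in characteristic $0$.

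\subsection*{Large packets}
The total ramification points of a map to $\mathbb P^1$ lie in one packet. The $2g+2$ Weierstrass points of a hyperelliptic curve are the basic example. One may ask whether all large packets come from total ramification, and how far $2g+2$ is from the maximum.\\

We answer both questions for non-isotrivial curves of large genus. Throughout, $k$ is an algebraically closed field, $B$ is a smooth projective connected curve over $k$, and $K=k(B)$. A curve over $K$ is \emph{isotrivial} if over $\overline K$ it is the base change of a curve over $k$.

\begin{Thm}\label{mainthm}
There is an absolute constant $g_0$ with the following property. Let $X$ be a smooth projective geometrically connected non-isotrivial curve of genus $g\ge g_0$ over $K$, and let $D$ be a divisor of degree $1$ on $X$. Then
\[\#\,j_D(X(\overline K))\cap J(\overline K)_{\operatorname{tors}}\le
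\begin{cases}
2g-2&\text{if $X$ is not hyperelliptic or $\operatorname{char}k=2$,}\\
2g+6&\text{if $\operatorname{char}k=0$,}\\
2g+18&\text{in all cases.}
\end{cases}\]
For every $g\ge g_0$ and suitable $K$, the first bound is attained if $\operatorname{char}k\ne2$, and the second bound is attained. If $\operatorname{char}k=p>2$ and $g$ is a power of $p$, there is a curve with at least $2g+10$ torsion points.
\end{Thm}

\begin{Cor}\label{cor}
The three bounds hold for every smooth projective connected curve of genus $g\ge g_0$ over an algebraically closed field that cannot be defined over the algebraic closure of the prime field.
\end{Cor}

Two points remain open. We have not computed $g_0$, and we do not determine the maximum in small genus. In odd characteristic we only locate the best additive constant for hyperelliptic curves between $10$ and $18$.

Theorem \ref{mainthm} is deduced from the following description of large packets.

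\begin{Thm}\label{thm_structure}
For every $\varepsilon\in(0,\frac12)$ there is $g_1(\varepsilon)$ with the following property. Let $X$ be a smooth projective geometrically connected non-isotrivial curve of genus $g\ge g_1(\varepsilon)$ over $K$, and let $F$ be a torsion packet with $\#F\ge\varepsilon g$. Then there is a separable morphism of curves $X_{\overline K}\to Y$ of degree at least $2$ which is totally ramified at $(1-\varepsilon)\#F$ or more points of $F$.
\end{Thm}

The proof starts, like that of \cite{LSW}, from Zhang's admissible pairing \cite{Zha93} and the lower bound for $\omega_a^2$ in terms of Zhang's invariant $\varphi$ \cite{Zha10}. We use these only to show that all relevant heights have the same order of magnitude. Next, in the spirit of Vojta \cite{Voj89}, a dimension count on $X^2$ gives a relation
\[\alpha(p_1^*\Omega+p_2^*\Omega)\sim_{\mathbb Q}Z+\sum_T\tau_TT,\qquad\tau_T>0,\quad\alpha=O(g^{-1/3}).\]
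Here $Z$ is the diagonal and $\Omega=\omega+F$. Since $Z^2=2-2g$, the correspondences $T$ have about $2g$ fixed points in total, although their total degree and height are small.

We show that one of them maps almost every $P\in F$ only to $P$. Otherwise, on each $T$ the preimage of a suitable neighborhood of $F$ splits into a part near the diagonal and a part far from it. The two parts are almost orthogonal, and this contradicts the Hodge index theorem. The argument is a quantitative form of the connectedness of nef and big divisors, which Bost \cite{Bos99} used on arithmetic surfaces.

\subsection*{Outline}
Section \ref{sec_graphs} fixes the language, and Section \ref{sec_admissible} collects what we need from the admissible pairing. Sections \ref{sec_green} and \ref{sec_aux} introduce the Green functions of a packet and the auxiliary divisor. The Hodge index theorem is applied in Sections \ref{sec_first} and \ref{sec_second}. Section \ref{sec_double} treats double covers. The two theorems are proved in Section \ref{sec_proof} and the corollary in Section \ref{sec_cor}.

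\section{Metrized graphs and arithmetic divisors}\label{sec_graphs}
In this section we recall some standard potential theory, see \cite{BR07} and \cite{Thu05}.

Let $\Gamma$ be a metrized graph with total length $\ell(\Gamma)$ and resistance function $r(x,y)$. The Laplacian is signed so that $\Delta f\ge0$ for superharmonic $f$. We write $f(\lambda)=\int f\,d\lambda$, and similarly for functions of two variables. For a probability measure $\nu$, the Green function $g_\nu$ is defined by $\Delta g_\nu(x,\cdot)=\delta_x-\nu$ and $g_\nu(x,\nu)=0$. It is symmetric and positive semidefinite, and
\[r(x,y)=g_\nu(x,x)+g_\nu(y,y)-2g_\nu(x,y).\]

For a nonzero positive measure $\kappa$ with finite support, define $G^\kappa$ by $(\Delta+\kappa)G^\kappa(x,\cdot)=\delta_x$. This is the Green function of the network in which each $x$ is joined to the ground with conductance $\kappa(x)$. It is symmetric, positive and positive semidefinite. It decreases as $\kappa$ increases, both pointwise and as a quadratic form. By the maximum principle, the sets $\{G^\kappa(x,\cdot)>t\}$ are connected and
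\begin{equation}\label{equ_harnack}
G^\kappa(x,y)\le G^\kappa(x,x),\qquad G^\kappa(x,z)G^\kappa(z,y)\le G^\kappa(x,y)G^\kappa(z,z).
\end{equation}
If $\nu$ has the same support as $\kappa$, Thomson's principle gives
\begin{equation}\label{equ_thomson}
G^\kappa(\lambda,\lambda)\le g_\nu(\lambda,\lambda)+\lambda(\Gamma)^2\sum_x\nu(x)^2/\kappa(x).
\end{equation}

A finite extension of $K$ rescales reduction graphs and multiplies intersection numbers by its degree. Our assertions are homogeneous, so we make such extensions without comment. In particular, we assume that all curves have semistable reduction, and that any given finite set of rational points of a reduction graph consists of vertices. Functions on a reduction graph are extended to the Berkovich curve by retraction.

An \emph{arithmetic divisor} $D$ on a smooth projective curve $Y/K$ is a $\mathbb Q$-divisor on a regular model, identified with its pullbacks. Equivalently, it is a divisor $D_K$ together with piecewise linear Green functions $w_v$ on the Berkovich curves $Y_v^{\mathrm{an}}$, $v\in|B|$. It is effective if and only if all $w_v\ge0$. We identify vertical divisors with their Green functions, and we write $\ff$ for the class of a fiber. The index $v$ is often omitted.

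The curvature $c_1(D)=\delta_{D_K}-\Delta w_v$ records the degrees of $D$ on the components of the fiber. We call $D$ \emph{semipositive} if $c_1(D)\ge0$ at all places. Let $h_D$ be the height, that is, the degree of $D$ on Zariski closures. If $D'$ has Green functions $w'_v$, then
\begin{equation}\label{equ_intersection}
D\cdot D'=h_D(D'_K)+\sum_v\int w'_v\,c_1(D).
\end{equation}
If $D$ is effective, then $h_D\ge0$ away from $D_K$. If moreover $D$ is semipositive and $h_D\ge0$ at the points of $D_K$, then $D$ is nef.

The minimum and the maximum of the Green functions define arithmetic divisors $D\wedge D'$ and $D\vee D'$. A maximum of semipositive divisors is semipositive. If $D\wedge D'=0$, then $D$ and $D'$ are disjoint on some model. It follows in general that
\begin{equation}\label{equ_minmax}
D\cdot D'=(D\wedge D')\cdot(D\vee D').
\end{equation}
Finally, for $\deg A>0$ the Hodge index theorem gives
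\begin{equation}\label{equ_hodge}
M^2\le2\mu\,M\cdot A-\mu^2A^2,\qquad\mu=\deg M/\deg A.
\end{equation}

\section{Torsion packets and the admissible pairing}\label{sec_admissible}
In this section we compare the heights attached to a packet. Let $X/K$ be non-isotrivial of genus $g\ge2$. Let $\cX_0$ be its minimal regular model and $\Gamma^0_v$ its reduction graphs. The relative dualizing sheaf $\omega_0$ is nef \cite{Szp81}. We put $\sK_0=c_1(\omega_0)$.

Zhang's Green function $g_v$ on $\Gamma_v^0$ has the property that $g_v(x,x)+g_v(x,\sK_0)$ is a constant $c_v$. His admissible pairing \cite{Zha93} is non-positive on classes of degree $0$, and for all $P,Q\in X(K)$ it satisfies
\[(P,Q)_a=P\cdot Q+\sum_vg_v(P,Q),\qquad(\omega,P)_a=-(P,P)_a.\]
Let $\varphi_v$ and $\epsilon_v$ be Zhang's invariants of $\Gamma^0_v$, and put $\ell^0_v=\ell(\Gamma_v^0)$. With an absolute constant $C$ we have
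\[12gc_v=4\varphi_v+\ell^0_v+\epsilon_v,\quad2\epsilon_v\le\ell^0_v+4\varphi_v,\quad\ell_v^0\le C\varphi_v,\quad\omega_a^2\ge\tfrac{g-1}{2g+1}\sum_v\varphi_v.\]
See \cite[Lemma 2.2, (2.5), (2.6) and Proposition 6.1]{LSW}. The second relation comes from a formula of de Jong \cite{dJo18}, and the third is due to \c{C}inkir \cite{Cin11}. Moreover $\omega_a^2>0$, see \cite[Section 7]{LSW}.

\begin{Lem}\label{lem_base}
For each torsion packet there is $H>0$ such that $\sum_vc_v\le CgH$ and $\sum_v\ell^0_v\le Cg^2H$, and such that every sum $F=P_1+\dots+P_s$ of distinct points of the packet satisfies
\begin{equation}\label{equ_base}
s^2H+\sum_{i\ne j}(P_i\cdot P_j)_{\cX_0}\le\omega_0\cdot F\le C(s+g)gH.
\end{equation}
Here $C$ is absolute. In particular $s\le C_0g$ for an absolute constant $C_0$.
\end{Lem}
\begin{proof}
The admissible class of $P_i-P_j$ is numerically a constant $b$, and adjunction for $P_i$ and $P_j$ gives $2gb=0$. Hence $(P_i,P_j)_a=-H$ and $(\omega,P_i)_a=H$ for all $i,j$ and one number $H$. The square of $\omega-(2g-2)P_i$ is non-positive, so $0<\omega_a^2\le4g(g-1)H$. The first two bounds follow.

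Put $S_v=\sum_ig_v(P_i,P_i)$. Then $\omega_0\cdot F=sH+\sum_vS_v$ and
\[0\le\sum_vg_v(F,F)=\sum_vS_v-s(s-1)H-\sum_{i\ne j}P_i\cdot P_j.\]
This gives the left inequality of \eqref{equ_base}. Further,
\[S_v=sc_v-g_v(F,\sK_0)\le sc_v+\tfrac12g_v(F,F)+\tfrac12g_v(\sK_0,\sK_0),\]
and $g_v(\sK_0,\sK_0)\le(2g-2)c_v$. Thus $\sum_vS_v\le(2s+2g)\sum_vc_v$, which gives the right inequality.
\end{proof}

\section{Green functions of a packet}\label{sec_green}
In this section we state the main step towards Theorem \ref{thm_structure} and set up its proof. Let $F=P_1+\dots+P_s$ be as above. Let $\cX\to\cX_0$ be the smallest blow-up on which the sections $P_i$ are disjoint. From now on $P_i$ denotes the section of $\cX$. The graph $\Gamma_v$ of $\cX$ arises from $\Gamma_v^0$ by attaching trees. Let $x_i\in\Gamma_v$ be the reduction of $P_i$. The Green function $\lambda_i$ of $P_i$ is positive exactly on its residue disc. We put $\psi=gH$ and
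\begin{equation}\label{equ_psi}
\psi_i=-P_i^2=\omega_0\cdot P_i+\sum_v\dist(x_i,\Gamma^0_v)\le\omega_0\cdot P_i+\sum_{j\ne i}(P_i\cdot P_j)_{\cX_0}.
\end{equation}

Let $Z\subset X^2$ be the diagonal. For a geometrically irreducible curve $T\ne Z$ in $X^2$, let $d_T$ be the larger of its degrees $d_1,d_2$ over the two factors. Let $e_T=T\cdot Z$, and let $m_{T,i}$ be its multiplicity at $(P_i,P_i)$. Adjunction gives $T^2\ge-4gd_T$, and the Hodge index theorem on $X^2$ gives $(e_T-d_1-d_2)^2\le2g(2d_1d_2-T^2)$. Hence
\begin{equation}\label{equ_e}
\sum_im_{T,i}\le e_T\le2d_T+2d_T\sqrt g+3g\sqrt{d_T}\le7gd_T.
\end{equation}

\begin{Pro}\label{pro_key}
Fix $\varepsilon,\eta\in(0,1)$ and $C_1>0$. Suppose that $s\ge\varepsilon g$ and that $\psi_i\le C_1\psi$ for all $i$. If $g$ is large in terms of $\varepsilon,\eta,C_1$, then some $T\ne Z$ satisfies $\sum_im_{T,i}>(1-\eta)d_Ts$.
\end{Pro}

The proof ends in Section \ref{sec_second}. Until then we suppose that there is a sequence of such $(X,F)$, over varying fields and with $g\to\infty$, for which
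\begin{equation}\label{equ_hyp}
\sum_im_{T,i}\le(1-\eta)d_Ts\qquad\text{for all }T\ne Z.
\end{equation}
Constants $C$ depend only on $\varepsilon,\eta,C_1$. The symbol $o(\cdot)$ refers to $g\to\infty$ with all other parameters fixed. All parameters are rational. Recall that $\varepsilon g\le s\le C_0g$.

Let $\omega=\omega_{\cX/B}$, $\Omega=\omega+F$ and $\sK=c_1(\Omega)$. Then $\sK=\sK_0+\sum_i\delta_{z_i}$, with $z_i$ on the segment from $\Gamma^0_v$ to $x_i$. As $\Omega\ge\omega_0$ and $\Omega\cdot P_i=0$, the divisor $\Omega$ is nef, and $\Omega^2\ge\omega_0^2>0$. On $\Gamma_v$ we put
\[\nu=\frac1s\sum_i\delta_{x_i},\qquad G=g_\nu,\qquad r(x)=r(x,\nu)+\frac{\ell(\Gamma_v)}s,\qquad r_i=r(x_i).\]
The function $r$ is $1$-Lipschitz, and $G(x,x)+\frac12r(\nu)\le r(x)$.

\begin{Lem}\label{lem_sizes}
We have $\sum_vr_i\le C\psi$ for each $i$. The numbers $\Omega^2$, $\sum_v\ell(\Gamma_v)$, $\sum_vr(\sK)$ and $\sum_vG(\sK,\sK)$ are at most $Cg\psi$.
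\end{Lem}
\begin{proof}
The bound on the length follows from Lemma \ref{lem_base} and \eqref{equ_psi}. If $x$ retracts to $x^0\in\Gamma_v^0$, put $\hat g(x)=g_v(x^0,x^0)+\dist(x,x^0)$. Then $r(x,y)\le2\hat g(x)+2\hat g(y)$. Also $\sum_v\hat g(x_i)\le\psi_i$ and $\hat g(\sK)\le(2g-2)c_v+\sum_i\hat g(x_i)$. This proves the bounds on $r$. With $\mu=\deg\Omega/s$, the Hodge index theorem gives
\[\sum_vG(\sK,\sK)\le-(\Omega-\mu F)^2=-\Omega^2+\mu^2\sum_i\psi_i.\qedhere\]
\end{proof}

The divisor $\hat P_i=P_i+G(x_i,\cdot)$ has curvature $\nu$. As $P_i-F/s$ is torsion, we have $\hat P_i\equiv F/s+b_i\ff$. Intersecting with $F$ gives $|b_i|\le C_1\psi/s$. Put $L=F+C_1\psi\ff$. Then $L$ is nef, and
\begin{equation}\label{equ_hat}
\hat P_i\equiv L/s-b_i'\ff\ \text{ with }b_i'\ge0,\qquad\hat P_i\cdot P_i=o(\psi).
\end{equation}

For a parameter $N\ge2$, let $G_N=G^\kappa$ with $\kappa=\sum_j\delta_{x_j}/(Nr_j)$. Integrating the defining equation and using \eqref{equ_thomson}, we get for large $g$
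\begin{equation}\label{equ_GN}
\sum_j\frac{G_N(x,x_j)}{r_j}=N,\qquad G_N(x,x)\le G(x,x)+\frac Nsr(\nu)\le r(x).
\end{equation}
The divisor $P_i^N=P_i+G_N(x_i,\cdot)$ is effective. Its Green function and its curvature are
\[w_i=\lambda_i+G_N(x_i,\cdot),\qquad\nu_i=\sum_j\gamma_{ij}\delta_{x_j},\quad\text{where }\gamma_{ij}=\frac{G_N(x_i,x_j)}{Nr_j}\le\frac1N.\]
If $\Gamma_v$ is a point, we put $G_N=0$ and $\nu_i=\nu$; the estimates on $\Gamma_v$ below are then trivial. Define
\[\theta_i^N=\max\{0,-P_i^N\cdot P_i\},\qquad\vartheta(N)=\limsup_{g\to\infty}\frac1{s\psi}\sum_i\theta_i^N.\]
Both are non-increasing in $N$. By \eqref{equ_hat} and \eqref{equ_GN} we have $P_i^N\cdot P_i=-\theta_i^N+o(\psi)$. Finally, put $V=G_N(\cdot,\sK)$ and $V_i=\Omega\cdot P_i^N=\sum_vV(x_i)$. By \eqref{equ_thomson} and Lemma \ref{lem_sizes},
\begin{equation}\label{equ_V}
\sum_iV_i\le\frac12\sum_v\bigl(G_N(s\nu,s\nu)+G_N(\sK,\sK)\bigr)\le CNg\psi.
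\end{equation}

\section{An auxiliary divisor on the square of the curve}\label{sec_aux}
In this section we construct the correspondences $T$. We may assume that the fiber components $C_x$ of $\cX$ are smooth. As in \cite[Section 6]{GS95}, we obtain a small resolution $\cY$ of $\cX\times_B\cX$ by blowing up the surfaces $C_x\times C_y$ in turn. We start with those having $x=y$. The fiber components $S_{xy}$ of $\cY$ are blow-ups of the $C_x\times C_y$. We identify a function $\Psi$ on pairs of vertices with the divisor $\sum\Psi(x,y)S_{xy}$.

Near a node $ab=t$ of $\cX$, the closure $\cZ$ of the diagonal has the equation $a_1/a_2=1$. Hence $\cZ\cong\cX$ and $\cZ|_{\cZ}=-\omega$, and $\Psi$ restricts on $\cZ$ to $x\mapsto\Psi(x,x)$. The Green function of $\cZ$ vanishes at $(x,y)$ unless $x$ and $y$ lie in the same open disc of $X_v^{\mathrm{an}}\setminus\Gamma_v$. In that case it equals $-\log|z(x)-z(y)|$, where $z$ identifies the disc with the unit disc.

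Put $\Omega_{12}=p_1^*\Omega+p_2^*\Omega$.

\begin{Lem}
There are $0<\alpha\le3g^{-1/3}$, finitely many curves $T\ne Z$ with closures $\cT$, numbers $\tau_T>0$ and a vertical divisor $\Phi\ge0$ such that
\begin{equation}\label{equ_aux}
\alpha\Omega_{12}\sim_{\mathbb Q}\cZ+\sum_T\tau_T\cT+\Phi.
\end{equation}
\end{Lem}
\begin{proof}
Choose $\alpha_0$ between $2g^{-1/3}$ and $3g^{-1/3}\le1$, put $n=\alpha_0m$, and let $m\to\infty$. As $\Omega$ is nef, $h^0(\cY,n\Omega_{12})\sim n^3\Omega^2\deg\Omega$, and this is at least $16m^3\Omega^2$. The number of conditions for vanishing to order $m$ along $\cZ$ is at most
\[\sum_{j<m}h^0(\cX,2n\Omega+j\omega)\le\sum_{j<m}h^0(\cX,(2n+j)\Omega)\le\tfrac92m^3\Omega^2+O(m^2).\]
So some nonzero section $f$ vanishes along $\cZ$ to an order $m'\ge m$. Take $\frac1{m'}\operatorname{div}f$.
\end{proof}

Let $n_i=1+\sum_T\tau_Tm_{T,i}$. Intersecting \eqref{equ_aux} with $Z$ on the generic fiber gives
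\begin{equation}\label{equ_sume}
\sum_T\tau_Te_T=(2+o(1))g,\qquad\sum_in_i\le Cg.
\end{equation}
We regard restrictions to $\cT$ as arithmetic divisors on the normalization of $T$. For divisors $D,D'$ on $\cX$, write $\langle D,D'\rangle_T=p_1^*D\cdot p_2^*D'\cdot\cT$. Then \eqref{equ_aux} yields
\begin{multline}\label{equ_identity}
\alpha\bigl((\deg D')\,\Omega\cdot D+(\deg D)\,\Omega\cdot D'\bigr)\\
=D\cdot D'+\sum_T\tau_T\langle D,D'\rangle_T+\sum_v\Phi(c_1(D),c_1(D')).
\end{multline}

\begin{Lem}\label{lem_small}
\begin{enumerate}[(a)]
\item Let $D$ and $D'$ be of the form $\sum_{i\in I}U_i+C_1\psi\ff$, where $U_i$ is semipositive and $P_i\le U_i\le P_i^N$. Then all terms on the right of \eqref{equ_identity} are non-negative, and their sum is $o(g^2\psi)$.
\item Let $U,U'$ be semipositive with $P_i\le U,U'\le P_i^N$, and let their heights at $P_i$ be at least $-\theta$. Then $\langle U,U'\rangle_T+m_{T,i}\theta\ge0$ for all $T$, and
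\[\sum_T\tau_T\bigl(\langle U,U'\rangle_T+m_{T,i}\theta\bigr)+\sum_v\Phi(c_1(U),c_1(U'))\le2\alpha V_i+n_i\theta.\]
\end{enumerate}
\end{Lem}
\begin{proof}
In (a) the divisors are nef, and $\Omega\cdot D\le CNg\psi$ by \eqref{equ_V}.

The first claim of (b) is clear if $T$ is a fiber of a projection. Otherwise put $R=p_1^*U\vee p_2^*U'$ and $E=p_1^*U\wedge p_2^*U'$. Let $\chi\ge0$ be the Green function of $E$. By \eqref{equ_minmax} and \eqref{equ_intersection},
\begin{equation}\label{equ_defect}
\langle U,U'\rangle_T+m_{T,i}\theta=\bigl(h_R(E_K)+m_{T,i}\theta\bigr)+\sum_v\int\chi\,c_1(R).
\end{equation}
The divisor $E_K$ has degree $m_{T,i}$. Each of its points is avoided by one of the effective divisors $R-p_1^*U$ and $R-p_2^*U'$, so $h_R\ge-\theta$ there. Thus all terms on the right of \eqref{equ_defect} are non-negative. Similarly $U\cdot U'\ge-\theta$, and the second claim follows from \eqref{equ_identity}.
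\end{proof}

Taking $U=P_i$, $U'\in\{P_i,P_i^N\}$ and $\theta=\psi_i$, we get for large $g$
\begin{equation}\label{equ_Phi}
\sum_{v,i}\Phi(x_i,x_i)\le Cg\psi,\qquad\sum_{v,i}\Phi(x_i,\nu_i)\le Cg\psi.
\end{equation}
We also need a Schwarz lemma in two variables.

\begin{Lem}\label{lem_schwarz}
For all vertices $x,y\in\Gamma_v$ and all $i$,
\[\Phi(x,y)\ge n_i\min\{w_i(x),w_i(y)\}-\alpha\bigl(V(x)+V(y)+2V(x_i)\bigr).\]
\end{Lem}
\begin{proof}
Assume $w_i(x)\ge w_i(y)$. On $X_v^{\mathrm{an}}$ put
\[W=w_i-\sum_j\gamma_{ij}\lambda_j,\qquad\tilde V=V-\sum_j\frac{V(x_j)}{Nr_j}\lambda_j.\]
Away from $F$, the function $W$ is harmonic and $\Delta\tilde V=\sK$. On the disc of $P_j$ with $j\ne i$, both functions are non-negative multiples of $1-\lambda_j/(Nr_j)$. So $\tilde V\ge0$ wherever $0\le W\le w_i(x_i)$.

The divisor $P_i-\sum_j\gamma_{ij}P_j$ is torsion. Hence, up to an additive constant, a positive multiple of $W$ equals $-\log|\xi|$ for a rational function $\xi$ whose only zero is $P_i$. Choose $(a_0,b_0)\in X^2(\overline K)$ reducing to a general point of $C_x\times C_y$. Let $Y$ be the normalization of a component through $(a_0,b_0)$ of the curve
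\[\xi(a)\xi(b_0)=\xi(b)\xi(a_0).\]
On $Y$ we have $W(a)-W(b)=w_i(x)-w_i(y)$, and the two pullbacks of $P_i$ coincide.

Put $n'=n_i-2\alpha V(x_i)/(Nr_i)$. If $n'\le0$, the assertion follows from $\Phi\ge0$ and $w_i(y)\le r_i$. Otherwise consider on $Y_v^{\mathrm{an}}$ the function
\[-\tfrac1{m'}\log\|f(a,b)\|+\alpha\tilde V(a)+\alpha\tilde V(b)-n'W(b),\]
where $\|f\|\le1$ is the model norm. As $f$ has multiplicity $m'n_i$ at $(P_i,P_i)$, this function is superharmonic on $\{W(b)>0\}$, including the points above $(P_i,P_i)$. It is non-negative on the boundary of that set, and hence at $(a_0,b_0)$. There the first term equals $\Phi(x,y)$. Since $(n_i-n')w_i(y)\le2\alpha V(x_i)$, the lemma follows.
\end{proof}

\section{A first application of the Hodge index theorem}\label{sec_first}
The goal of this section is to show that, under \eqref{equ_hyp}, the functions $G_N(x_i,\cdot)$ are concentrated on sets of bounded complexity.

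\begin{Pro}\label{pro_theta}
We have $\vartheta(N)\to0$ as $N\to\infty$.
\end{Pro}
\begin{proof}
Fix $N_0\ge2$ and $\rho\in(0,1)$, and put $N=N_0/\rho^2$. Write $\bar\theta^N=\frac1s\sum_i\theta_i^N$. We intersect \eqref{equ_aux} with the square of
\[M=(\cZ+G)-(1-\rho)(\cZ+G_N)=\rho\cZ+\Psi\]
and estimate the four terms. The restriction of $M$ to $P_i\times\cX$ is $\hat P_i-(1-\rho)P_i^N$.

\emph{The left hand side.} The class $p_{1*}(M^2)$ is $-\rho^2\omega$ plus the vertical divisor
\[x\mapsto2\rho\Psi(x,x)-\int(\partial_y\Psi(x,y))^2dy.\]
The functions $G(x,\cdot)$ and $G_N(x,\cdot)$ have energy at most $r(x)$, so this is at least $-6r(x)$. By symmetry and Lemma \ref{lem_sizes}, we get $\alpha M^2\cdot\Omega_{12}\ge-o(g\psi)$.

\emph{The diagonal.} The divisor $M|_{\cZ}$ has degree $-\rho(2g-2)$. Its height at $P_i$ is $(1-\rho)\theta_i^N+o(\psi)$. So \eqref{equ_hodge} with $A=F$ gives
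\[M^2\cdot\cZ\le-4g\rho(1-\rho)\bar\theta^N+C\rho^2g\psi+o(g\psi).\]

\emph{The vertical part.} On the two rulings of $S_{xy}$, the divisor $M$ has the degrees $\nu(y)-(1-\rho)\kappa(y)G_N(x,y)$ and $\nu(x)-(1-\rho)\kappa(x)G_N(x,y)$. By the Hodge index theorem on $S_{xy}$, the number $M^2\cdot S_{xy}$ is at most twice their product. As $\Phi\ge0$, we obtain
\[M^2\cdot\Phi\le2\sum_v\Bigl(\Phi(\nu,\nu)+\sum_{i,j}\gamma_{ij}\gamma_{ji}\Phi(x_i,x_j)\Bigr)\le o(\psi)+\frac{Cg\psi}N.\]
Here we used Lemma \ref{lem_small}(a), the bound $\gamma_{ji}\le1/N$, and \eqref{equ_Phi}.

\emph{The curves $T$.} Fix $T$ and drop it from the notation. As $M$ is symmetric, we may assume that $p_1$ has degree $d$. Put $L'=\sum_iP_i^{N_0}+C_1\psi\ff$ and $\zeta_T=\langle L',L\rangle_T/s$. Then $\sum_T\tau_T\zeta_T=o(g\psi)$ by Lemma \ref{lem_small}(a).

Let $f_i=p_{2*}p_1^*G_{N_0}(x_i,\cdot)\ge0$, with $f_i=0$ if $p_2$ is constant. Lemma \ref{lem_small}(b), applied to $P_i^{N_0}$ and $P_i^N$, gives
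\begin{equation}\label{equ_PPN}
\langle P_i,P_i^N\rangle_T\ge-m_i\theta_i^{N_0}-\sum_vf_i(\nu_i).
\end{equation}
We claim that
\begin{equation}\label{equ_err}
\sum_{v,i}f_i(\nu_i)=\sum_{v,i,j}\gamma_{ij}f_i(x_j)\le\zeta_T+C\rho ds\psi.
\end{equation}
The measure $\Delta f_i$ is a difference of two positive measures of mass $d$. Hence $|f_i(y)-f_i(y')|\le d\,r(y,y')$, and so $f_i(x_j)\le f_i(\nu)+dr_j$. Moreover $\sum_{v,i}f_i(\nu)=\langle L'-L,L\rangle_T/s\le\zeta_T$. Thus the terms with $r_j\le\rho r_i$ contribute at most $\zeta_T+\rho d\sum_{v,i}r_i$.

For the other terms fix $j$. By \eqref{equ_GN}, the sum of $G_{N_0}(x_i,\cdot)$ over all $i$ with $r_i<r_j/\rho$ is at most $N_0r_j/\rho$. As $\gamma_{ij}\le1/N$, these terms contribute at most $\rho d\sum_{v,j}r_j$. This proves \eqref{equ_err}.

Now put $\omega_i^*=2-m_i/d\in[1,2]$, and apply \eqref{equ_hodge} on $T$ with $A=\sum_i\omega_i^*\,p_1^*P_i$. We have $\omega^*_im_i\le d$. Hence \eqref{equ_hat}, \eqref{equ_PPN} and \eqref{equ_err} give
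\[M\cdot A\le ds\bar\theta^{N_0}+4\zeta_T+C\rho ds\psi,\qquad-A^2\le Cds\psi.\]
By \eqref{equ_hyp} we have $\deg A\ge(1+\eta)ds$, so $0\le\mu\le\rho e/((1+\eta)ds)\le C\rho$. Therefore
\[M^2\cdot\cT\le\frac{2\rho e_T}{1+\eta}\bar\theta^{N_0}+C\rho^2e_T\psi+C\zeta_T.\]

We add the four estimates using \eqref{equ_sume}, divide by $4\rho g\psi$, and let $g\to\infty$. This gives
\[(1-\rho)\,\vartheta(N_0/\rho^2)\le\frac{\vartheta(N_0)}{1+\eta}+C\rho.\]
Letting $N_0\to\infty$ and then $\rho\to0$ proves the proposition.
\end{proof}

On $\Gamma_v$ we consider the measure $\mathsf m=dx+\sum_jr_j\delta_{x_j}$. Its mass, summed over $v$, is at most $Cg\psi$. We put
\[\Sigma_i(\delta)=\{x\in\Gamma_v: G_N(x_i,x)>\delta r_i\}.\]
The \emph{weight} of a set of pairs $(v,i)$ is the sum of the corresponding numbers $r_i$.

\begin{Lem}\label{lem_tight}
For $\delta,\zeta\in(0,1)$ there is $\Lambda$ with the following property. If $N$ is large and then $g$ is large, the pairs with $\mathsf m(\Sigma_i(\delta))>\Lambda r_i$ have weight at most $\zeta g\psi$.
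\end{Lem}
\begin{proof}
For $N\ge N_0$ the kernel $G'=G_N-G_{N_0}$ is positive semidefinite, and $\sum_{v,i}G'(x_i,x_i)\le(\vartheta(N_0)+o(1))s\psi$. By Proposition \ref{pro_theta} we can fix $N_0$ so that the pairs with $G'(x_i,x_i)>\delta r_i/4$ have weight at most $\zeta g\psi/2$. We discard these pairs.

Fix $v$ and $x\in\Gamma_v$. Let $I$ be a set of remaining indices with $x\in\Sigma_i(\delta)$, such that all $r_i$ lie in one interval $[R,2R)$. The function $\sum_{i\in I}G_N(x_i,\cdot)/r_i$ attains its maximum at some $x_j$ with $j\in I$. By \eqref{equ_GN} and the Cauchy--Schwarz inequality,
\[\delta\,\#I\le N_0+\sum_{i\in I}G'(x_i,x_j)/r_i\le N_0+\tfrac\delta2\,\#I.\]
Hence $\#I\le2N_0/\delta$.

Suppose that $\mathsf m(\Sigma_i(\delta))>\Lambda r_i$. As $\Sigma_i(\delta)$ is connected and $r$ is $1$-Lipschitz, the part of $\Sigma_i(\delta)$ where $r\le(\Lambda+1)r_i$ has mass at least $\Lambda r_i$. On this part we also have $r>\delta r_i$. So each point lies in at most $(2N_0/\delta)(2+\log_2((\Lambda+1)/\delta))$ of these parts. The weight of the pairs in question is therefore $O(g\psi\log\Lambda/\Lambda)$, with a constant independent of $N$ and $\Lambda$. We take $\Lambda$ large.
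\end{proof}

\section{A second application of the Hodge index theorem}\label{sec_second}
In this section we finish the proof of Proposition \ref{pro_key}. We fix a small $\delta>0$, then a large $N$, and we write $\theta_i=\theta_i^N$. Constants $C_\delta$ may depend on $\delta$ but not on $N$. We call a quantity \emph{negligible} if it is at most
\[\bigl(C\delta+C_\delta\vartheta(N)+C_\delta/N+o(1)\bigr)g\psi.\]

Let $\Lambda$ be given by Lemma \ref{lem_tight} for the parameters $(\delta,\delta)$. Put $\delta'=\delta^3/(\Lambda+1)^2$, and let $\Lambda'$ be given by the same lemma for $(\delta',\delta)$. A pair $(v,i)$ is \emph{good} if
\[G_N(x_i,x_i)>2\delta r_i,\qquad\mathsf m(\Sigma_i(\delta))\le\Lambda r_i,\qquad\mathsf m(\Sigma_i(\delta'))\le\Lambda'r_i.\]
Otherwise it is \emph{bad}.

For a bad pair we put $t_i=G_N(x_i,x_i)$. For a good pair we choose $t_i\in(\delta r_i,2\delta r_i)$ so that $w_i|_{\Gamma_v}$ takes the value $t_i$ only inside edges on which its slope is at least $\delta/(2\Lambda)$ in absolute value. This is possible because the excluded values have measure at most $\delta r_i/2$. We have $\sum_{v,i}t_i\le C\delta g\psi$.

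Let $U_i$ be the arithmetic divisor with Green function $u_i=(w_i-t_i)^+$. It is semipositive, and $P_i\le U_i\le P_i^N$. Its height at $P_i$ is at least $-\theta_i'$, where $\theta'_i=\theta_i+\sum_vt_i$. Put $O_i=\{u_i>0\}\subset X_v^{\mathrm{an}}$. For a bad pair this is the residue disc of $P_i$.

By \eqref{equ_sume} there is a set $I$ of at least $(1-\eta/2)s$ indices with $n_i\le C$. We put $U=\sum_{i\in I}U_i$. The sum $\Theta=\sum_{i\in I}\theta_i'$ is negligible.

\begin{Lem}\label{lem_neighbors}
Let $(v,i)$ be good. Then $O_i$ meets at most $C_\delta$ of the sets $O_j$. If it meets $O_j$, then $t_j\le C_\delta t_i$, and $w_j\ge r_i/C_\delta$ on $O_i$. Moreover, every $O_j$ meets at most $C_\delta$ sets $O_i$ with $(v,i)$ good.
\end{Lem}
\begin{proof}
On $\Sigma_i(\delta)$ we have $\delta r_i<r\le(\Lambda+1)r_i$. Suppose that $O_i$ meets $O_j$. If $(v,j)$ is bad, then $x_j\in\Sigma_i(\delta)$ and $t_j\le r_j\le(\Lambda+1)r_i$.

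If $(v,j)$ is good, there is a point $x\in O_i\cap O_j\cap\Gamma_v$. Then $t_j\le r(x)\le(\Lambda+1)r_i$ and $r_j\ge\delta r_i/(\Lambda+1)$. By \eqref{equ_harnack},
\[G_N(x_i,x_j)>\delta^2r_ir_j/r(x)\ge\delta'r_i.\]

In both cases $x_j\in\Sigma_i(\delta')$ and $r_j>\delta'r_i$. So there are at most $\Lambda'/\delta'$ such $j$, and \eqref{equ_harnack} gives $w_j\ge\delta\delta'r_i$ on $O_i$. For good $(v,j)$, the last assertion is a case of the first. For bad $(v,j)$, all the sets $O_i$ in question contain $x_j$, so they meet each other.
\end{proof}

Let $T$ be a curve in \eqref{equ_aux} that is not a fiber of a projection, say with $\deg p_1=d_T$. On $T$ we define the effective divisors
\[E_i=p_1^*U_i\wedge p_2^*U_i,\qquad A_i=p_1^*U_i-E_i,\qquad E=\sum_{i\in I}E_i,\qquad A=\sum_{i\in I}A_i.\]
So $p_1^*U=E+A$, where $E$ is the part near the diagonal. Let $Z_T$ be the restriction of $\cZ$. We put
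\[\beta_{T,j}=\langle P_j^N,P_j^N\rangle_T+m_{T,j}\theta_j,\qquad\beta_T=\sum_{j\in I}\beta_{T,j}.\]
By Lemma \ref{lem_small}(b) and \eqref{equ_V}, the sum $C_\delta\sum_T\tau_T\beta_T$ is negligible.

\begin{Lem}\label{lem_orthogonal}
We have $E\cdot A\le C_\delta\beta_T$ and $Z_T\cdot A\le2\beta_T$.
\end{Lem}
\begin{proof}
We denote the two images of a point of $T_v^{\mathrm{an}}$ by $x$ and $y$. Put
\[R_j=p_1^*P_j^N\vee p_2^*P_j^N,\qquad\bar w_j=\min\{w_j(x),w_j(y)\},\qquad\beta_{j,v}=\int\bar w_j\,c_1(R_j).\]
By \eqref{equ_defect} we have $\sum_v\beta_{j,v}\le\beta_{T,j}$. The divisor $A_j'=R_j-p_2^*P_j^N$ has Green function $(w_j(x)-w_j(y))^+$, and $c_1(A_j')\le c_1(R_j)$. The difference $\phi_j=A_j'-A_j$ is vertical, with $0\le\phi_j\le t_j$.

For levels $t\ge t_j$, let $E_j(t)$ be the divisor with Green function $(\bar w_j-t)^+$. Its curvature is non-negative where this function vanishes, and it is at least $-c_1(R_j)$ elsewhere. So the mass of its negative part satisfies
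\begin{equation}\label{equ_negative}
t\,\|c_1(E_j(t))^-\|\le\beta_{j,v}.
\end{equation}
By \eqref{equ_intersection} and \eqref{equ_defect} we have $A_j'\cdot E_j(t)\le\beta_{T,j}$. By \eqref{equ_negative} we have $-\phi_j\cdot E_j(t)\le\beta_{T,j}$. Thus
\begin{equation}\label{equ_diagterm}
A_j\cdot E_j(t)\le2\beta_{T,j}.
\end{equation}
This applies to $E_j=E_j(t_j)$. It also applies to $E_j^0=p_1^*P_j\wedge p_2^*P_j$, for which $t=G_N(x_j,x_j)$.

Next let $i\ne j$, and let $\chi_i$ be the Green function of $E_i$. The Green functions of $A_j$ and $A'_j$ vanish on the open set $\mathbb D_i$ where both $x$ and $y$ lie in the disc of $P_i$. Hence
\[A_j\cdot E_i=\sum_v\int\chi_i\,c_1(A_j).\]
The term at $v$ vanishes unless $(v,i)$ is good and $O_i$ meets $O_j$. In that case, the symmetry of the Laplacian shows that it equals
\[\int\chi_i\,c_1(A_j')-\int\phi_j\,c_1(E_i).\]
Outside $\mathbb D_i$ we have $\chi_i\le r_i$, and therefore $\chi_i\le C_\delta\bar w_j$ by Lemma \ref{lem_neighbors}. So the first integral is at most $C_\delta\beta_{j,v}$. The second is at least $-C_\delta\beta_{i,v}$, by \eqref{equ_negative} and $t_j\le C_\delta t_i$. By Lemma \ref{lem_neighbors}, each index occurs in at most $C_\delta$ such terms at $v$. Together with \eqref{equ_diagterm}, this proves the first bound.

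The divisor $Z_T-\sum_{j\in I}E_j^0$ is effective. Where its Green function is positive, we have $u_j(x)=u_j(y)$ for all $j\in I$. So it is disjoint from $A$. Likewise $E_i^0$ is disjoint from $A_j$ for $i\ne j$. The second bound now follows from \eqref{equ_diagterm}.
\end{proof}

Let $\cW=\sum\tau_T\,\cT|_{\cZ}$, where the sum runs over those $T$ that are not fibers. This is an effective divisor on $\cX$.

\begin{Lem}\label{lem_main}
We have $\omega\cdot\cW\le Cg\psi$, and $(\#I)^2H-\cW\cdot U$ is negligible.
\end{Lem}
\begin{proof}
Let $\mathcal Q=\sum\tau_TQ$, summed over the fibers $T=Q\times X$ and $T=X\times Q$ in \eqref{equ_aux}. Restriction of \eqref{equ_aux} to $\cZ$ gives
\[\cW\equiv2\alpha\Omega+\omega-\mathcal Q-\Phi|_{\cZ}.\]
Hence $\Omega\cdot\cW\le(1+2\alpha)\Omega^2$. As $\omega=\Omega-L+C_1\psi\ff$ with $L$ nef, the first claim follows.

For the second claim we intersect with $U$. We have $\Omega\cdot U\ge0$. Lemma \ref{lem_small}(a) with $D=D'=U+C_1\psi\ff$ gives $\mathcal Q\cdot U\le o(g\psi)$. The divisors $\omega-\omega_0$ and $U_i-P_i$ are effective and vertical, so \eqref{equ_base} gives
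\[\omega\cdot U\ge\omega_0\cdot U\ge\sum_{i\in I}\omega_0\cdot P_i\ge(\#I)^2H.\]
It remains to show that $\sum_{i\in I}\sum_v\int\Phi(x,x)\,\mu_i$ is negligible, where $\mu_i=c_1(U_i)$.

For a bad pair, $\mu_i=\delta_{x_i}$. For a good pair, $\mu_i$ is the sum of $\nu_i|_{O_i}$ and of atoms of mass at least $\delta/(2\Lambda)$ on the level set $w_i=t_i$. The parts $\nu_i|_{O_i}$ contribute at most $(C_\delta/N)\sum_{v,j}\Phi(x_j,x_j)$ by Lemma \ref{lem_neighbors}. This is negligible by \eqref{equ_Phi}.

On the support of $\mu_i$ we have $w_i\ge t_i$, and $V\le C_\delta V(x_i)$ by \eqref{equ_harnack}. By Lemma \ref{lem_schwarz}, the function
\[\Phi_i=\Phi-n_it_i+C_\delta\alpha V(x_i)\]
is non-negative on the support of $\mu_i\otimes\mu_i$. Lemma \ref{lem_small}(b), applied to $U_i$ and $\theta_i'$, gives
\[\sum_v\Phi_i(\mu_i,\mu_i)\le n_i\theta_i+C_\delta\alpha V_i.\]
The remaining atoms of $\mu_i$ have mass at least $\delta/(2\Lambda)$. So they contribute at most $n_it_i+(2\Lambda/\delta)\Phi_i(\mu_i,\mu_i)$. The sum of these numbers over $v$ and $i\in I$ is negligible.
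\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_key}]
Let $\rho\in(0,1)$. On each $T$ that is not a fiber, we apply \eqref{equ_hodge} to $M=E+\rho Z_T$ and $A$. By \eqref{equ_hyp} we have $\deg A\ge\eta d_Ts/2$. By \eqref{equ_e} it follows that $0\le\mu\le Ce_T/(d_Ts)\le C$.

As $U$ is semipositive, \eqref{equ_intersection} gives
\[E\cdot p_1^*U\ge-\sum_{i\in I}m_{T,i}\theta_i',\qquad A\cdot p_1^*U\ge-d_T\Theta.\]
With $p_1^*U=E+A$ and Lemma \ref{lem_orthogonal}, we obtain
\begin{gather*}
M\cdot A\le C_\delta\beta_T,\qquad-A^2\le d_T\Theta+C_\delta\beta_T,\\
M^2\ge2\rho\,Z_T\cdot p_1^*U+\rho^2Z_T^2-\sum_{i\in I}m_{T,i}\theta_i'-C_\delta\beta_T.
\end{gather*}
Note that $Z_T\cdot p_1^*U=U\cdot\cT|_{\cZ}$ and $Z_T^2=-\omega\cdot\cT|_{\cZ}$. Summing \eqref{equ_hodge} with the weights $\tau_T$, we get
\[2\rho\,\cW\cdot U-\rho^2\omega\cdot\cW\le C\Theta+C_\delta\sum_T\tau_T\beta_T.\]
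We have $(\#I)^2H\ge\varepsilon^2g\psi/4$. So Lemma \ref{lem_main} shows that $(\varepsilon^2\rho/2-C\rho^2)g\psi$ is negligible. We choose $\rho$ so that the bracket is positive, then $\delta$ small, then $N$ large. This contradicts Proposition \ref{pro_theta}.
\end{proof}

\section{Torsion points on double covers}\label{sec_double}
In this section we assume $\operatorname{char}k\ne2$. Let $\pi\colon X\to Y$ be a double cover with involution $\iota$ and $b$ branch points, where $X$ is non-isotrivial. We call $Q\in Y(\overline K)$ \emph{special} if it has two preimages $P,\iota P$ and $P-\iota P$ is torsion.

Fix finitely many special points. We take the smallest regular semistable model of $Y$ on which they and the branch points are disjoint sections. We now write $\Gamma_v$ for its graphs and $x_Q$ for the reduction of a point $Q$. A point of $Y_v^{\mathrm{an}}$ is \emph{split} if it has two preimages. If an open disc contains exactly one branch point, its boundary point is not split.

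For a special point $Q$, choose a function $u$ with divisor $n(P-\iota P)$ and $u\cdot\iota^*u=1$. After squaring, $u=1$ at all ramification points. The function $\phi=\frac1n\bigl|\log|u|\bigr|$ descends to $Y^{\mathrm{an}}_v$ and vanishes at the non-split points. Where $\phi|_{\Gamma_v}$ is positive, it is harmonic apart from a unit source at $x_Q$. So its energy is $\phi(x_Q)$.

\begin{Lem}\label{lem_phi}
We have $\sum_v\phi(x_Q)=-Q^2$. For every unit flow $f$ on $\Gamma_v$ from $x_Q$ to the non-split locus, $\phi(x_Q)$ is at most the integral of $f^2$ over the split locus.
\end{Lem}
\begin{proof}
The residue disc of $Q$ lifts to two discs. By the maximum principle, $|u|\le1$ on the one containing $P$. So the leading Taylor coefficient of $u$ at $P$ has order $n\phi(x_Q)$ at $v$. This coefficient is a rational section of the $n$-th power of the conormal bundle of $Q$, which proves the equality. The inequality is the Cauchy--Schwarz inequality applied to $\phi(x_Q)=-\int f\,d\phi$.
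\end{proof}

\begin{Pro}\label{pro_positive}
Suppose that $Y$ has genus $1$, or that it is isotrivial of positive genus. Suppose that a set $F'$ of $s'\ge0.99b$ branch points lies in one torsion packet of $Y$. If $b$ is larger than an absolute constant, this packet contains no special point.
\end{Pro}
\begin{proof}
Let $Q$ be a special point in the packet. Assume first that $Y=Y_0\otimes_kK$. Torsion points of the Jacobian are constant. So $Q$ and the points of $F'$ are constant, after a translation if the genus is $1$. Let $o$ be the vertex corresponding to $Y_0$. Then $-Q^2=\sum_v\dist(x_Q,o)$.

As $s'>b/2$, some residue disc at $o$ contains exactly one branch point. So $o$ is not split, and $\phi(x_Q)\le\dist(x_Q,o)$. Since $X$ is non-isotrivial, some branch point is non-constant, and it meets $Q$ at some place. At this place $x_Q\ne o$, and some branch point $W$ separates from $Q$ at $x_Q$. Part of the flow can be sent to $x_W$, so the inequality is strict. This contradicts Lemma \ref{lem_phi}.

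Now let $Y$ be a non-isotrivial elliptic curve. Its minimal graphs are circles of lengths $\ell_v\ge0$, and $\ell=\sum_v\ell_v>0$. If $Q$ retracts to the point $o$ of the circle, then $-Q^2=\ell/12+\sum_v\dist(x_Q,o)$. Let $\mathcal R_v$ be the resistance from $o$ to the non-split locus. By Lemma \ref{lem_phi} and the triangle inequality for resistances, it suffices to show that $\sum_v\mathcal R_v<\ell/12$.

Let $i_v$ be the local intersection number on the minimal model, and $g_v$ the Green function of the Haar measure. Then $g_v(x,x)=\ell_v/12$. The N\'eron--Tate height of $W-W'$ is a multiple of $\sum_v(i_v+g_v)(W,W')$, so this sum vanishes for distinct $W,W'\in F'$. Hence the numbers
\[\mathcal E_v=g_v(F',F')+\sum_{W\ne W'\in F'}i_v(W,W')\]
have sum $s'\ell/12$.

For $W\in F'$, let $z_W$ be the point on the path from the circle to $W$ at distance $\max_{W'\ne W}i_v(W,W')$ from the circle. The discs beyond the $z_W$ containing the points $W$ are disjoint. So $z_W$ is non-split for all but at most $b-s'\le s'/50$ of the $W$. A unit flow from $o$, divided equally among at least $s'/40$ of these $z_W$, has energy at most $C\mathcal E_v/s'^2$ off the circle.

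If at least $s'/20$ points of $F'$ retract to within $\ell_v/20$ of $o$, we use only those, and the energy on the circle is at most $\ell_v/20$. Otherwise $F'$ gives this arc less than half of its Haar mass. Testing with a trapezoid function then gives $\ell_v\le Cg_v(F',F')/s'^2$. In both cases $\mathcal R_v\le\ell_v/20+C\mathcal E_v/s'^2$. Thus $\sum_v\mathcal R_v\le\ell/20+C\ell/s'<\ell/12$.
\end{proof}

Now let $Y=\mathbb P^1$, so that $b=2g+2$. A point is split if and only if every direction at it contains an even number of branch points. Let $Q_i$ be special points, with reductions $x_i$ and functions $\phi_i$.

For an oriented edge, let $\kappa$ be the proportion of the branch points lying behind it, and put $\sigma=\kappa(1-\kappa)/(b-1)$. Let $f_i$ be the unit flow from $x_i$ that is divided equally among the branch points. It equals $1-\kappa$ if $Q_i$ lies behind the edge, and $-\kappa$ otherwise. We call an edge \emph{essential} if each side has at least two branch points. On such an edge $f_i^2>2\sigma$. Some cross-ratio of branch points is non-constant, so an essential edge exists at some place.

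For any two other marked points, $-Q_i^2$ is the total length of the edges separating $Q_i$ from both. One sees this by moving the three points to $0,1,\infty$. In particular $\sum_v\dist(x_i,x_j)=-Q_i^2-Q_j^2$ for $i\ne j$. Averaging over pairs of branch points, and using $\int(f_i-f_j)^2=\dist(x_i,x_j)$, we get
\begin{equation}\label{equ_tree}
\sum_v\int(f_i^2-\sigma)=-Q_i^2,\qquad\sum_v\int(f_if_j-\sigma)=0\quad(i\ne j).
\end{equation}

\begin{Pro}\label{pro_eight}
If $Y=\mathbb P^1$ and $g\ge36$, there are at most eight special points.
\end{Pro}
\begin{proof}
Suppose that there are nine. Put $f=(f_1,\dots,f_9)$ and $S=\sum_if_i$. By \eqref{equ_tree} and Lemma \ref{lem_phi},
\[\sum_{v,i}\phi_i(x_i)=\sum_v\int\bigl(\tfrac34|f|^2+\tfrac14S^2-27\sigma\bigr).\]
We decompose the flow $S$ into paths. This gives $S=\sum_if_i^*$, where $f_i^*$ is a unit flow from $x_i$ to the reductions of the branch points, and no $f_i^*$ runs against $S$. Put $\tilde f=\frac34f+\frac14f^*$.

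Orient an edge so that $S\ge0$, and let $j$ of the $Q_i$ lie behind it. Then $S=j-9\kappa$, $f\cdot f^*=(1-\kappa)S$ and $|f^*|^2\le S^2$. Hence
\[\tfrac34|f|^2+\tfrac14S^2-|\tilde f|^2\ge\tfrac3{16}\bigl((j-1)(1-\kappa)^2+(9-j)\kappa^2+(S-1+\kappa)^2\bigr).\]
Here $j\ge1$. The bracket equals $72\kappa^2$ for $j=1$ and $72(1-\kappa)^2$ for $j=9$, and it is at least $\frac12$ otherwise. So the right side exceeds $27\sigma$ on essential edges, and it is at least $27\sigma$ if $\sigma=0$.

Each remaining edge has exactly one branch point on one side. It is not split, and some $Q_i$ lies on that side, so $\frac34|f|^2>27\sigma$. Altogether $\sum_{v,i}\phi_i(x_i)$ exceeds the integral of $|\tilde f|^2$ over the split loci. This contradicts Lemma \ref{lem_phi}.
\end{proof}

\begin{Pro}\label{pro_two}
If $Y=\mathbb P^1$, $\operatorname{char}k=0$ and $g\ge5$, there are at most two special points.
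\end{Pro}
\begin{proof}
Suppose that there are three, and let $\jmath_i=-\phi_i'$ be the currents. We have $\int f_i\jmath_i=\int\jmath_i^2=\phi_i(x_i)$. So \eqref{equ_tree} and Lemma \ref{lem_phi} give
\[\sum_v\int\Xi=0,\qquad\text{where }\Xi=\sum_{i=1}^3(f_i-\jmath_i)^2-3\sigma.\]
On an inessential edge $\Xi\ge0$, because either $\sigma=0$, or all $\jmath_i$ vanish and $f_i^2\ge\sigma$. On an essential edge where at most one current is nonzero, $\Xi>0$. The set $\cC_i=\{\phi_i>0\}\subset\Gamma_v$ is the component of the split locus containing $x_i$, or it is empty. So it suffices to show that $\int\Xi>0$ whenever two of these sets coincide, say $\cC_2=\cC_3=\cC\ne\emptyset$.

Let $o\in\cC$ be the median of $x_1,x_2,x_3$. The cover is trivial over $\cC$. We choose the functions $u_2,u_3$ to be of absolute value less than $1$ on the same sheet. Take positive integers $a,a'$ such that $u=u_2^au_3^{-a'}$ has absolute value $1$ above $o$. Then $|u|=1$ above each direction at $o$ that contains neither $Q_2$ nor $Q_3$. In the direction of $Q_2$, the function $\log|u|$ has nonzero slope by the maximum principle.

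Thus the reduction of $u$ at either preimage of $o$ is $cz^n$ with $n\ne0$. Here $z$ is a coordinate in which $Q_2,Q_3$ reduce to $0,\infty$. As $\operatorname{char}k=0$, the zeros of $cz^n-1$ are simple. So $u-1$ has at most two zeros above any other direction. Since $u=1$ at the ramification points, such a direction contains zero or two branch points, and in the second case $cz^n=1$.

Suppose that $x_1\in\cC$. Then the same argument applies to every pair of the $Q_i$, so every direction at $o$ contains at most two branch points. Let $Q_1$ reduce to $1$. A direction other than $0,1,\infty$ that contains branch points satisfies $cz^n=1$ and $c'(1-z)^{n'}=1$. After an embedding into $\mathbb C$, it lies on two circles with distinct centers. So there are at most two such directions, and $b\le10$. This is excluded.

Hence $x_1\notin\cC$, and the direction of $Q_1$ contains exactly two branch points. They separate at a point $o'$, and the path from $o$ to $x_1$ passes through $o'$. Let $l$ be the length of $[o,o']$. On this segment $\jmath_1=0$, so $\Xi\ge(1-2/b)^2-6/b^2>\frac14$.

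Let $\jmath$ be the current of the Green function of $\cC$ with pole $o$ and zero boundary values. If its energy is $R$, then its energy outside $[o,o']$ is $R-R^2/l\le l/4$. Consider an essential edge in $\cC$ outside $[o,o']$. For some $i\in\{2,3\}$ the path from $x_i$ to this edge passes through $o$, and then $|\jmath_i|\le|\jmath|$ on it. Therefore
\[\Xi\ge f_1^2+\tfrac12f_i^2-\jmath^2-3\sigma\ge-\jmath^2\]
on this edge. It follows that $\int\Xi>0$.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{thm_structure}}\label{sec_proof}
In this section we combine the previous results and give the examples.

\begin{proof}[Proof of Theorem \ref{thm_structure}]
By Lemma \ref{lem_base}, the right hand sides of \eqref{equ_psi} for the whole packet have sum at most $Cg\psi$. We discard at most $\frac\varepsilon2\#F$ points, so that the remaining $s$ points satisfy $\psi_i\le C_1\psi$ with $C_1$ depending only on $\varepsilon$. For $\eta\le\frac12$ and large $g$, Proposition \ref{pro_key} gives a curve $T\ne Z$ with $\sum_im_{T,i}>(1-\eta)d_Ts$. This $T$ is not a fiber. By \eqref{equ_e} we have $d_T\le d_0$, with $d_0$ depending only on $\varepsilon$.

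We take $\eta=\varepsilon/(2d_0)$. Then $m_{T,i}=d_T$ for all but at most $\varepsilon s/2$ indices. So $p_1^*P=p_2^*P$ on $T$ for all $P$ in a set $F_1$ of at least $(1-\varepsilon)\#F$ points.

The functions $\xi$ on $X_{\overline K}$ with $p_1^*\xi=p_2^*\xi$ on $T$ form a proper subfield of $\overline K(X)$. For distinct $P,P'\in F_1$, let $\xi$ have divisor $n(P-P')$ with $n>0$. Then $p_1^*\xi/p_2^*\xi$ is constant, and it equals $1$ above a third point of $F_1$. So $\xi$ lies in the subfield. The subfield therefore defines a morphism $X_{\overline K}\to Y$ of degree at least $2$, and each $P\in F_1$ is alone in its fiber. In characteristic $p$ the subfield is closed under taking $p$-th roots in $\overline K(X)$, so the morphism is separable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $F$ be a packet with $\#F\ge2g-1$. We apply Theorem \ref{thm_structure} with a small absolute $\varepsilon$. It gives a cover $\pi\colon X\to Y$ of degree $n$ that is totally ramified at $s'\ge(1-\varepsilon)(2g-1)$ points of $F$. The Riemann--Hurwitz formula gives $(n-1)(s'-2)\le2g$, so $n=2$. A separable double cover in characteristic $2$ has at most $g+1$ ramification points. Hence $\operatorname{char}k\ne2$.

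If $Y$ has genus $g'$, then $s'\le b=2g+2-4g'$. So $s'\ge0.99b$ and $C_0g'<s'$. The set $\pi(F)$ lies in a packet of $Y$. By Lemma \ref{lem_base}, either $g'\le1$ or $Y$ is isotrivial. As $F$ contains a ramification point, every unramified point of $F$ maps to a special point.

If $g'\ge1$, Proposition \ref{pro_positive} gives $\#F\le b\le2g-2$, a contradiction. So $X$ is hyperelliptic. Propositions \ref{pro_eight} and \ref{pro_two} give $\#F\le2g+18$ in general, and $\#F\le2g+6$ in characteristic $0$.

We turn to the examples. A double cover of a non-isotrivial elliptic curve, branched at $2g-2$ torsion points, has genus $g$. It is non-isotrivial, and it is not hyperelliptic for $g\ge4$. Its ramification points lie in one packet.

Next consider the non-isotrivial curve
\[y^2=x^{2g+2}+tx^{g+1}+1\]
over $k(t)$, whose genus $2$ case is the family studied in \cite{Poo00}. The map $(x,y)\mapsto(x^{g+1},y)$ to a conic is totally ramified at the four points above $x=0,\infty$. So they lie in one packet. This packet contains two conjugate points, and hence all Weierstrass points. It has at least $2g+6$ elements.

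Finally let $q\ge5$ be a power of $p=\operatorname{char}k>2$. Choose distinct $a_1,\dots,a_4\in\mathbb F_q$, and put $b_1=t$ and $b_j=a_j$ for $j>1$. Let $X\subset\mathbb P^1\times\mathbb P^1$ be defined by
\[\sum_{i=1}^4(x-a_i)^{q+1}\prod_{j\ne i}\frac{z-b_j}{a_i-a_j}=0.\]
We have $(x-a_i)^{q+1}=(x-a_i)(x^q-a_i)$. By Lagrange interpolation, the coefficient of $z^3$ vanishes. So the equation reads $A_0x^{q+1}-A_1(x^q+x)+A_2=0$ with quadratic polynomials $A_l(z)$.

The polynomial $A_0A_2-A_1^2$ has degree at most $4$ and vanishes at all $b_i$. Its derivative at $z=t$ is a nonzero multiple of
\[\sum_{j>1}\frac{(a_1-a_j)^2}{(t-a_j)\prod_{l\ne j}(a_j-a_l)}\ne0.\]
Hence it has exactly the four simple zeros $b_i$. Over any other value of $z$, the equation has $q+1$ distinct roots. Over $b_i$ its only point is $P_i=(a_i,b_i)$, and $X$ is smooth there because the zero $b_i$ is simple.

So $X$ is smooth of bidegree $(q+1,2)$ and genus $q$, and $x$ is its hyperelliptic map. At $t=a_1$ it degenerates to the singular stable curve $(z-x)(z-x^q)=0$, so it is non-isotrivial. The map $z$ is totally ramified at the $P_i$ and unramified elsewhere. Thus
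\[(q+1)P_i\sim(q+1)P_1,\qquad\omega\sim q\sum_iP_i-2(q+1)P_1.\]
It follows that the $P_i$ lie in the packet of the Weierstrass points. They are not Weierstrass points, since $x$ is a local parameter at each of them. With their conjugates, the packet has at least $2g+10$ elements.
\end{proof}

\section{Proof of Corollary \ref{cor}}\label{sec_cor}
In this section we deduce the corollary by specialization, as is done for the bound of \cite{LSW} in Section 8 there. Let $k$ be the algebraic closure of the prime field, and let $F$ be a finite subset of a packet of $X$. We spread out $X$ to a smooth family over a $k$-variety $S$, such that $F$ extends to disjoint sections with torsion differences. If $X$ is not hyperelliptic, we shrink $S$ so that no fiber is hyperelliptic.

By assumption, the map from $S$ to the moduli space of curves is non-constant. We choose an irreducible curve in $S$ on which it is non-constant. Over the function field of this curve we obtain a non-isotrivial curve of genus $g$ with $\#F$ points in one packet. Theorem \ref{mainthm} gives the required bound on $\#F$.\qed

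\end{document}
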